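\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,array}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\labelenumi}{{\rm\theenumi}}
\renewcommand{\theenumi}{{\rm(\roman{enumi})}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbf Z}
\newcommand{\K}{\mathbf K}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rk}

\title[Lowering operators and socles of restrictions]
{Modular lowering operators and the socle of the restriction
from ${\rm GL}_n$ to ${\rm GL}_{n-1}$}
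\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let the ground field have characteristic $p$. Given a $\GL_{n-1}$-high weight
vector of a co-Weyl module for $\GL_n$, a positive root $\alpha$ and $d<p$, we
determine when some lowering operator of weight $-d\alpha$, of any form, takes
it to a nonzero $\GL_{n-1}$-high weight vector. We also give a combinatorial
description of the $\GL_{n-1}$-socle of an irreducible $\GL_n$-module in every
level less than $p$. The criterion is sufficient in all levels, and we show that
it ceases to be necessary in level $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper has two aims. The first is to find the exact reach of the method of
lowering operators, which goes back to Carter and Lusztig~\cite{CL} and was
adapted to modular branching by Kleshchev~\cite{K} and Shchigolev~\cite{S1,S2}.
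The second is to extend Kleshchev's description of the socle of a restriction
beyond the first level.

Let $\K$ be an algebraically closed field of characteristic $p>0$. We embed
$\GL_{n-1}$ in $\GL_n=\GL_n(\K)$ as the upper left block. For $\lambda$ in the set
$X^+(n)$ of dominant weights, $\nabla_n(\lambda)$ is the co-Weyl module and
$L_n(\lambda)$ is its simple socle. We write $\mu\leftarrow\lambda$ if
$\lambda_1\ge\mu_1\ge\lambda_2\ge\cdots\ge\mu_{n-1}\ge\lambda_n$.
Up to scalars, $\nabla_n(\lambda)$ has one nonzero $\GL_{n-1}$-high weight vector
$f_{\mu,\lambda}$ of each weight $\mu\leftarrow\lambda$, and it has no
others~\cite[Corollary~3.3]{BKS}.

The weight $\mu$ is {\it normal} for $\lambda$ if $f_{\mu,\lambda}\in L_n(\lambda)$.
It is {\it good} for $\lambda$ if $L_{n-1}(\mu)$ embeds in $L_n(\lambda)$.
Its {\it level} is $\sum_{i<n}(\lambda_i-\mu_i)$. Thus the $\GL_{n-1}$-socle of
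$L_n(\lambda)$ is the multiplicity free sum of the modules $L_{n-1}(\mu)$ with
$\mu$ good. The problem of describing normal and good weights was stated
in~\cite{BK}. The closest earlier results are these:
\begin{itemize}
\item the solution in level $1$, see~\cite{K};
\item the solution for generalized Jantzen--Seitz weights, see~\cite{BKS};
\item the criterion for one of the operators $T_{i,j}^{(d)}(M,1)$, $d<p$, to take
$f_{\mu,\lambda}$ to a nonzero high weight vector,
see~\cite[Theorems~6.6 and~6.8]{S1};
\item the criterion for normality when $\mu$ is obtained by removing $d<p$ nodes
from a single row of $\lambda$, see~\cite{S2}.
\end{itemize}
The operators of~\cite{S2} are more powerful than those of~\cite{S1}, but they are
applied only to the highest weight vector. Applying them to an arbitrary
$f_{\mu,\lambda}$ is left open there.

We turn to the statements. All congruences are modulo $p$, and $[i..j)$, $(i..j]$,
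etc.\ are intervals of integers. We put
$$
\ell_i:=\lambda_i-i,\qquad m_i:=\mu_i-i.
$$
Let $\alpha(i,j)$, $i<j$, be the positive roots and $U^-(n)$ the negative part of
the hyperalgebra of $\GL_n$. For $1\le i<j\le n$ and $1\le d<p$, we order the
rectangle $\Pi:=[i..j)\times[0..d)$ componentwise and put
\begin{align*}
\mathfrak C&:=\{(k,g)\in\Pi: m_i-m_k\equiv g\},\\
\mathfrak X&:=\{(k,g)\in\Pi: m_i-\ell_{k+1}-1\equiv g\},\\
\mathfrak Y&:=\{(k,g)\in\Pi: m_i-m_{k+1}-1\equiv g\}\qquad(\text{if }j<n).
\end{align*}
A map $\varphi$ between subsets of $\Pi$ is {\it weakly decreasing}
({\it increasing}) if $\varphi(v)\le v$ (resp.\ $\varphi(v)\ge v$) for all $v$.

\begin{theorem}\label{thm:lower}
Let $\mu\leftarrow\lambda$, $1\le i<j\le n$ and $1\le d<p$. There exists
$F\in U^-(n)$ of weight $-d\alpha(i,j)$ such that $Ff_{\mu,\lambda}$ is a nonzero
$\GL_{n-1}$-high weight vector if and only if both of the following hold:
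\begin{enumerate}
\item\label{low1} there is a weakly decreasing injection
$\mathfrak X\to\mathfrak C\setminus\{(i,0)\}$;
\item\label{low2} if $j<n$, then $(j-1,d-1)\in\mathfrak Y$ and there is a weakly
increasing injection $\mathfrak X\to\mathfrak Y\setminus\{(j-1,d-1)\}$.
\end{enumerate}
\end{theorem}

After the substitution $s=d-g$, the criterion of~\cite{S1} consists of \ref{low1}
and \ref{low2} with the extra demand that the first injection land in the line
$g=0$. Theorem~\ref{thm:lower} removes this demand and shows that no other choice of
operators can do better. As $\mu$ is arbitrary, the theorem can be iterated. Its case
$\mu=(\lambda_1,\ldots,\lambda_{n-1})$, $j=n$ is the question answered in~\cite{S2}.
For normal $\mu$, a step with $d\ge p$ splits into steps with $d<p$ performed on the
$p$-adic digits (see Section~\ref{proofs}).

Our second theorem concerns good weights. By Proposition~\ref{prop:steinberg}, it
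is enough to consider {\it restricted} $\lambda$, for which all
$\lambda_i-\lambda_{i+1}<p$. A {\it segment} is a finite, possibly empty, interval
of integers. For a segment $N$, let $N(c)$ be the number of its elements congruent
to $c$. We put
$$
\langle N,N'\rangle:=\sum\nolimits_{c\in\Z/p\Z}N(c)\bigl(N'(c)-N'(c-1)\bigr).
$$
A pair $\mu\leftarrow\lambda$ defines, for $1\le i<n$, the segments
$$
A_i:=(\ell_{i+1}+1..m_i],\qquad B_i:=(m_i..\ell_i],\qquad H_i:=A_i\sqcup B_i.
$$
So $B_i$ lists the contents of the nodes removed from row $i$, and $A_i$ lists the
contents of the remaining nodes of that row with no node of $\lambda$ below them.

\begin{definition}\label{def:strings}
A string is a sequence of residues of the form $(c,c-1,\ldots,c-k)$, $k\ge0$.
Let $N_1,\ldots,N_{n-1}$ be segments of length less than $p$. Their family of
strings $N$ is built as follows. Read $N_{n-1},\ldots,N_1$ in turn, each in
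decreasing order. Append the residue $c$ being read to a longest string that ends
with $c+1$. If there is no such string, start a new string $(c)$.
\end{definition}

In this way we get the families $A$, $B$ and $H$. Let $h(A,B)$ be the number of
triples $(S,S',k)$, where $S\in A$, $S'\in B$, $k\ge1$, and the first $k$ terms of
$S$ are the last $k$ terms of $S'$. The {\it defect} of the pair is
$$
\df(\lambda,\mu):=h(A,B)-\sum\nolimits_{i<j}\langle A_j,B_i\rangle.
$$

\begin{theorem}\label{thm:socle}
Let $\lambda$ be restricted and $\mu\leftarrow\lambda$.
\begin{enumerate}
\item\label{soc1} If $\df(\lambda,\mu)=0$, then $\mu$ is good for $\lambda$.
\item\label{soc2} Suppose that at least one of the families $A$, $B$ consists of
strings of length less than $p$. If $\mu$ is good for $\lambda$, then
$\df(\lambda,\mu)=0$.
\end{enumerate}
In particular, a weight of level less than $p$ is good if and only if its defect
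is zero.
\end{theorem}

The theorem gives the whole socle if, for instance, $\lambda_1-\lambda_n<2p$ or all
strings of $H$ are shorter than $p$. It also gives a branching rule for symmetric
groups (Corollary~\ref{cor:sym}).

For example, let $p=3$ and $\lambda=(3,2,1,1,0)$. For $\mu=(2,1,1,1)$, we have
$A=\{(0)\}$, $B=\{(0,2)\}$, $h(A,B)=0$ and
$\langle A_4,B_1\rangle+\langle A_4,B_2\rangle=-1+1=0$. So $\mu$ is good, although
by Theorem~\ref{thm:lower} no lowering operator leads to it from $(3,1,1,1)$.
The other weights of level $2$ are $(3,1,1,0)$ and $(2,2,1,0)$. They have defects
$0$ and $1$.

One would like to drop the hypothesis in \ref{soc2}. This is impossible: for every
$p$ there is a good weight of level $p$ with positive defect
(Proposition~\ref{prop:sharp}). We do not obtain a criterion for the pairs in which
both $A$ and $B$ contain a string of length at least $p$. Nor do we describe all
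normal weights.

Both theorems come from one product formula for operators depending on a parameter
$u$. Lowering operators with a parameter are familiar from Yangians~\cite{M}, and the
use of the order of a zero in $u$ as an invariant is borrowed from the theory of
$R$-matrices~\cite{KKK}. Definition~\ref{def:strings} is the generic extension
of~\cite{R} for the cyclic quiver, studied in~\cite{DD}. The dimension count in
Lemma~\ref{lem:rigid} is in the manner of Schofield~\cite{Sc}. The form of
Theorem~\ref{thm:socle} was suggested by the conjectures of Lapid and
M\'\i nguez~\cite{LM} and by Chan's solution~\cite{C1,C2} of the analogous problem
for complex representations of $p$-adic groups. No result of the works named in this
paragraph is needed in the proofs.

Section~\ref{vectors} collects elementary facts on the vectors $f_{\mu,\lambda}$.
We claim no novelty for them; compare~\cite{BKS,BK}. The product formula is proved in
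Section~\ref{coeff}. Section~\ref{strings} interprets strings and the defect in terms
of linear algebra. Section~\ref{proofs} contains the proofs of the main results.

\section{High weight vectors}\label{vectors}

Let $\Tr_n$ and $\Tr_n^-$ be the groups of upper and lower triangular matrices in
$\GL_n$. We realize $\nabla_n(\lambda)$ as the space of regular functions $\varphi$
on $\GL_n$ with $\varphi(bg)=\lambda(b)\varphi(g)$ for $b\in\Tr_n^-$. The action is
$(h\varphi)(g)=\varphi(gh)$. Let $\Delta_i$ and $\Delta'_i$ be the minors in rows
$1,\ldots,i$ and in columns $1,\ldots,i$ and $1,\ldots,i-1,n$ respectively.
We may take
\begin{equation}\label{eq:f}
f_{\mu,\lambda}={\det}^{\lambda_n}\prod_{i=1}^{n-1}
\Delta_i^{\mu_i-\lambda_{i+1}}(\Delta'_i)^{\lambda_i-\mu_i},
\end{equation}
since this function is a high weight vector of weight $\mu$.

Let $e_{i,j}$ be the matrix units and $g_0:=1+\sum_{i<n}e_{i,n}$. The group
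$\Tr_n^-\cap g_0\Tr_{n-1}g_0^{-1}$ is trivial, and
$\dim\Tr_n^-+\dim\Tr_{n-1}=n^2$. Hence
\begin{equation}\label{eq:dense}
\Tr_n^-g_0\Tr_{n-1}\text{ is dense in }\GL_n.
\end{equation}

Adding one integer to all entries of $\lambda$ and $\mu$ affects none of our
statements. So we may assume $\lambda_n=0$ whenever convenient. For $n=1$, the empty
weight is regarded as normal.

\begin{lemma}\label{lem:trunc}
Let $\mu\leftarrow\lambda$.
\begin{enumerate}
\item\label{tr1} If $\mu$ is normal for $\lambda$, then $(\mu_2,\ldots,\mu_{n-1})$
is normal for $(\lambda_2,\ldots,\lambda_n)$.
\item\label{tr2} If $\mu_{n-1}=\lambda_n$ and $(\mu_1,\ldots,\mu_{n-2})$ is normal
for $(\lambda_1,\ldots,\lambda_{n-1})$, then $\mu$ is normal for $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{tr1} Adding $s$ times the first column to the last one replaces $\Delta'_1$ by
$\Delta'_1+s\Delta_1$ and fixes the other minors in~\eqref{eq:f}. The top coefficient
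in $s$ shows that $f_{(\lambda_1,\mu_2,\ldots,\mu_{n-1}),\lambda}\in L_n(\lambda)$.
Now restrict functions to the lower right block $1\times\GL_{n-1}$. A translate of the
highest weight vector by a lower unitriangular matrix restricts to a translate of the
highest weight vector. So $L_n(\lambda)$ is mapped into
$L_{n-1}(\lambda_2,\ldots,\lambda_n)$, and the claim follows.

\ref{tr2} Let $\lambda_n=0$. Exchanging the last two columns turns $f_{\mu,\lambda}$
into the function $f_{(\mu_1,\ldots,\mu_{n-2}),(\lambda_1,\ldots,\lambda_{n-1})}$ of
the upper left block. By hypothesis, the latter is a linear combination of
$\GL_{n-1}$-translates of the highest weight vector
$\prod_i\Delta_i^{\lambda_i-\lambda_{i+1}}$.
\end{proof}

We put $\lambda^\circ:=(\lambda_2,\ldots,\lambda_{n-1})$, so that
$\lambda^\circ\leftarrow\mu$.

\begin{lemma}\label{lem:zigzag}
The $\GL_{n-1}$-module generated by $f_{\mu,\lambda}$ is simple if and only if
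$\lambda^\circ$ is normal for $\mu$. Hence $\mu$ is good for $\lambda$ if and only if
$\mu$ is normal for $\lambda$ and $\lambda^\circ$ is normal for $\mu$.
\end{lemma}
\begin{proof}
The dual of this module is the span of the functions $h\mapsto f_{\mu,\lambda}(gh)$
on $\GL_{n-1}$, where $g\in\GL_n$, with the action by left translations. The matrix
$g_0$ is conjugate to $g_1:=1+e_{1,n}$ under $\Tr_{n-1}^-$. So
$\Tr_n^-g_1\GL_{n-1}$ is dense by~\eqref{eq:dense}, and the dual module is generated
by $h\mapsto f_{\mu,\lambda}(g_1h)$.

Let $h'$ be obtained from $h$ by moving the first row to the bottom and then
transposing. Then $\Delta'_i(g_1h)=\pm\Delta_{i-1}(h')$, where $\Delta_0=1$. Also
$\Delta_i(g_1h)=\pm\Delta'_i(h')$ for $i<n-1$, and
$\Delta_{n-1}(g_1h)=\det(g_1h)=\pm\det h'$. Therefore
$f_{\mu,\lambda}(g_1h)=\pm f_{\lambda^\circ,\mu}(h')$. Left translations of $h$ are
right translations of $h'$. Finally, $f_{\lambda^\circ,\mu}$ generates a simple
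submodule of $\nabla_{n-1}(\mu)$ exactly when it lies in $L_{n-1}(\mu)$.
\end{proof}

\begin{proposition}\label{prop:steinberg}
Let $\lambda=\sum_kp^k\lambda^{(k)}$ with restricted $\lambda^{(k)}\in X^+(n)$.
Then $\mu$ is normal {\rm(}good{\rm)} for $\lambda$ if and only if
$\mu=\sum_kp^k\mu^{(k)}$, where each $\mu^{(k)}$ is normal {\rm(}resp.\ good{\rm)} for
$\lambda^{(k)}$. A weight that is good for a restricted weight is itself restricted.
\end{proposition}
\begin{proof}
Let $N$ be the unipotent radical of $\Tr_{n-1}$, and let $Z$ be the subspace of
$L_n(\lambda^{(0)})$ killed by the Lie algebra of $N$. The module
$L_n(\lambda^{(0)})$ is simple over the Lie algebra of $\GL_n$, and only its highest
weight line is killed by all $e_{i,j}$ with $i<j$ (see~\cite[II.3]{J}). So a nonzero
weight vector of $Z$ is taken to a nonzero vector of this line by some product
$\prod_{i<n}e_{i,n}^{a_i}$ with $0\le a_i<p$. Hence distinct weights of $Z$ are
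incongruent modulo $p$. As $N$ acts on $Z$ through the Frobenius map, it acts
trivially. Therefore
$$
\bigl(L_n(\lambda^{(0)})\otimes M^{[1]}\bigr)^N=Z\otimes(M^N)^{[1]}
$$
for every $\GL_n$-module $M$, where $[1]$ is the Frobenius twist. Steinberg's tensor
product theorem now gives the claim on normal weights.

Call $\lambda_1-\mu_1,\mu_1-\lambda_2,\ldots,\mu_{n-1}-\lambda_n$ the differences of
the pair $(\lambda,\mu)$. We have shown that a pair is normal if and only if, for every
$k$, the $k$th $p$-adic digits of its differences are the differences of a normal pair
with restricted first member. The differences of $(\mu,\lambda^\circ)$ are those of
$(\lambda,\mu)$ without the first and the last. So the other two claims follow from
Lemma~\ref{lem:zigzag}.
\end{proof}

\section{Coefficients}\label{coeff}

In this section $\lambda_n=0$, so that $\nabla_n(\lambda)$ consists of polynomials in
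the matrix entries. Let $x=(x_1,\ldots,x_n)$ be a column and
$\xi=(\xi_1,\ldots,\xi_n)$ a row. We treat two settings at once, indexed by
$\eps\in\{0,1\}$. The entries $x_k$, $\xi_k$ with $k\le n-\eps$ are independent
variables. If $\eps=1$, we put $x_n:=1$ and $\xi_n:=0$.

Let $W$ be the Gaussian (Wick) functional on polynomials in these variables:
$$
W\bigl(P(x)P'(\xi)\bigr):=\bigl(P'(\partial/\partial x)P\bigr)(0).
$$
It is defined over $\Z$. It is invariant under the action
$(hP)(x,\xi):=P(h^{-1}x,\xi h)$ of $\GL_{n-\eps}$. For $k\le n-\eps$, it satisfies
\begin{equation}\label{eq:wick}
W(\xi_kP)=W(\partial P/\partial x_k),\qquad W(x_kP)=W(\partial P/\partial\xi_k).
\end{equation}
Let $u$ be one more variable and $[r]:=(u+1)\cdots(u+r)$. We put
$I(P):=\sum_rW(P_r)/[r]$, where $P_r$ is the part of $P$ of degree $r$ in $\xi$.

\begin{definition}\label{def:R}
Let $Q(x,\xi)$ be homogeneous of degree $r$ in $\xi$. For
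$\varphi\in\nabla_n(\lambda)$, we define $R_Q\varphi\in\nabla_n(\lambda)\otimes\K(u)$ by
$$
(R_Q\varphi)(g):=[r+\lambda_1]\cdot I\bigl(Q\cdot\varphi(g(1-x\xi))\bigr).
$$
\end{definition}

The invariance of $W$ gives
\begin{equation}\label{eq:equiv}
hR_Q\varphi=R_{hQ}\,h\varphi\qquad(h\in\GL_{n-\eps}).
\end{equation}
If $\eps=1$, then $1-x\xi$ has the same last column as the identity matrix. A generic
matrix with this last column is the product of a lower unitriangular matrix and an
element of $\Tr_{n-1}$. Hence
\begin{equation}\label{eq:lowering}
R_Qf_{\mu,\lambda}\in\bigl(U^-(n)f_{\mu,\lambda}\bigr)\otimes\K(u)
\qquad\text{if }\eps=1.
\end{equation}

We use the coordinates
$$
X_i:=x_i+x_n\ \ (i<n),\qquad X_n:=x_n,\qquad
\eta_i:=\xi_n-\xi_1-\cdots-\xi_{i-1}\ \ (i\le n).
$$
From now on, a {\it monomial} is a monomial in the $X_i$ and $\eta_i$. If $\eps=1$,
then $X_n=1$ and $\eta_1=0$ are not allowed as factors. For a monomial $Q$, let
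$\beta_i$ be its degree in $X_1,\ldots,X_i$ and $\gamma_i$ its degree in
$\eta_1,\ldots,\eta_i$.

Put $X_0:=0$. In these coordinates, \eqref{eq:wick} gives
\begin{equation}\label{eq:wick2}
\begin{aligned}
W(\xi_kP)&=W(\partial P/\partial X_k)&&(k<n),\\
W((X_k-X_{k-1})P)&=W(\partial P/\partial\eta_k)&&(\eps<k\le n).
\end{aligned}
\end{equation}
So if $\eps=0$ and $\beta_n=\gamma_n$, then $W(Q)$ is the number of ways to match each
factor $X_i$ of $Q$ with its own factor $\eta_k$, $k\le i$. If $\eps=1$, then
$\pm W(Q)$ is the number of ways to match each factor $\eta_i$ with its own factor
$X_k$, $k<i$. Matching the factors in order of increasing $i$, we see that each number,
if nonzero, is a product of positive integers not exceeding
$\max\{\beta_n,\gamma_n\}$. Thus for $\beta_n,\gamma_n<p$ we have, in $\K$,
\begin{equation}\label{eq:nonzero}
W(Q)\ne0\iff
\begin{cases}
\beta_i\le\gamma_i\text{ for all }i&\text{if }\eps=0,\ \beta_n=\gamma_n;\\
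\gamma_{i+1}\le\beta_i\text{ for all }i<n&\text{if }\eps=1.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:product}
For a monomial $Q$ of degree $r$ in $\xi$, we have over $\Z$
$$
(R_Qf_{\mu,\lambda})(g_0)=W(Q)\prod_{i=1}^{n-1}\;
\prod_{c\in A_i}(u+c+r-\beta_i)\prod_{c\in B_i}(u+c+r+\eps-\gamma_i).
$$
\end{lemma}
\begin{proof}
Let $D_{2i-1}$ and $D_{2i}$ be the values of $\Delta'_i$ and $\Delta_i$ at the matrix
$g_0(1-x\xi)=g_0-X\xi$, and let $D_0:=1$. The formula for the determinant of a rank one
perturbation gives
$$
D_{2i-1}=1-\sum_{k\le i}(X_k-X_{k-1})\eta_k,\qquad D_{2i}=1-\sum_{k\le i}X_k\xi_k.
$$
By~\eqref{eq:wick2}, we get $W((1-D_j)Q)=e_j(Q)W(Q)$, where
$$
e_{2i-1}(Q):=i-\eps+\gamma_i,\qquad e_{2i}(Q):=i+\beta_i.
$$
Moreover, $1-D_j=q_1+\cdots+q_j$, where $q_{2i-1}=X_i\eta_i$ and
$q_{2i}=-X_i\eta_{i+1}$. Each nonzero $q_s$ is a monomial up to sign, and
multiplication by it raises $r$ and all $e_j$ with $j\ge s$ by one.

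We claim that for $j_1\ge\cdots\ge j_l$,
\begin{equation}\label{eq:claim}
I(QD_{j_1}\cdots D_{j_l})=\frac{W(Q)}{[r+l]}\prod_{k=1}^l\bigl(u+k+r-e_{j_k}(Q)\bigr).
\end{equation}
This is clear for $l=0$. For $l>0$, write $QD_{j_l}=Q-\sum_{s\le j_l}q_sQ$ and apply
the inductive hypothesis to each term. The factors with $k<l$ are the same for $Q$ and
for all $q_sQ$. What remains is
$$
\frac{W(Q)}{[r+l-1]}-\frac{e_{j_l}(Q)W(Q)}{[r+l]}
=\frac{W(Q)}{[r+l]}\bigl(u+l+r-e_{j_l}(Q)\bigr),
$$
which proves~\eqref{eq:claim}.

Apply this to the $\lambda_1$ factors of~\eqref{eq:f}. The $k$th factor is $\Delta_i$ if
$k-i\in A_i$ and is $\Delta'_i$ if $k-i\in B_i$. Putting $c=k-i$ gives the lemma.
\end{proof}

Fix $b\in\Z$. If $W(Q)\ne0$ in $\K$, then the polynomial in Lemma~\ref{lem:product}
vanishes at $u=-b$ to the order
\begin{equation}\label{eq:order}
\sum\nolimits_i\bigl(A_i(b-r+\beta_i)+B_i(b-r-\eps+\gamma_i)\bigr).
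\end{equation}
We call~\eqref{eq:order} the {\it order} of $Q$. For a space $\cQ$ of polynomials,
let $o(\cQ,\varphi)$ be the least order of vanishing at $u=-b$ of the vectors
$R_Q\varphi$, $Q\in\cQ$.

\begin{lemma}\label{lem:order}
Let $\cQ$ be a $\Tr_{n-1}$-stable space spanned by finitely many monomials of degree
$r$ in $\xi$, and let $f=f_{\mu,\lambda}$.
\begin{enumerate}
\item\label{o1} $o(\cQ,f)$ is the least order of a monomial $Q\in\cQ$ with $W(Q)\ne0$.
\item\label{o2} If $\cQ$ is stable under a subgroup $M$ of $\GL_{n-\eps}$ and
$\varphi\in\K Mf$, then $o(\cQ,\varphi)\ge o(\cQ,f)$.
\item\label{o3} Suppose that the minimum in \ref{o1} is attained at only one monomial
$Q_0$, and that the other monomials span a $\Tr_{n-1}$-stable subspace $\cQ_1$. Then the
leading coefficient of $R_{Q_0}f$ at $u=-b$ is a nonzero $\GL_{n-1}$-high weight vector.
Its weight is $\mu$ plus the weight of $\cQ/\cQ_1$.
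\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:equiv}, we have $(R_Qf)(h'g_0h)=\lambda(h')\mu(h)(R_{hQ}f)(g_0)$ for
$h'\in\Tr_n^-$ and $h\in\Tr_{n-1}$. So \ref{o1} follows from~\eqref{eq:dense}.
Part \ref{o2} is immediate from~\eqref{eq:equiv}.

For \ref{o3}, let $\psi(Q)$ be the coefficient of $(u+b)^{o(\cQ,f)}$ in $R_Qf$. Then
$h\psi(Q)=\mu(h)\psi(hQ)$ for $h\in\Tr_{n-1}$. By \ref{o1}, we have $\psi(\cQ_1)=0$ and
$\psi(Q_0)\ne0$.
\end{proof}

A {\it path} in $[a..b]$ is a sequence of integers
$a\le z_1\le\cdots\le z_{n-1}\le b$. Paths are compared componentwise. For segments
$N_1,\ldots,N_{n-1}$, we put
$$
N[z]:=\sum\nolimits_iN_i(z_i),\qquad
\rho_{a,b}(N):=\min\{N[z]:z\text{ is a path in }[a..b]\}.
$$
A path attaining the minimum is called {\it optimal} for $N$.

\begin{proposition}\label{prop:ineq}
Let $\mu\leftarrow\lambda$ and $a\le b$.
\begin{enumerate}
\item\label{in1} If $\mu$ is normal for $\lambda$ and $b-a<p$, then
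$A[z]+B[w]\ge\rho_{a,b}(H)$ for all paths $z\le w$ in $[a..b]$.
\item\label{in2} Let $f_{\nu,\lambda}\in\K\GL_{n-1}f_{\mu,\lambda}$, and let
$A'_i$, $B'_i$ be the segments of $(\lambda,\nu)$. Then
\begin{align*}
\rho_{a,b}(A')+\rho_{b,b}(B')&\ge\rho_{a,b}(A)+\rho_{b,b}(B),\\
\rho_{a,b}(B')+\rho_{a,a}(A')&\ge\rho_{a,b}(B)+\rho_{a,a}(A).
\end{align*}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\eps=0$ and $r=b-a$. Monomials of bidegree $(r,r)$ correspond to pairs of paths by
$z_i=a+\beta_i$, $w_i=a+\gamma_i$. The order of such a monomial is $A[z]+B[w]$.

\ref{in1} Let $\cQ$ consist of all polynomials of bidegree $(r,r)$.
By~\eqref{eq:nonzero}, the monomials with $W(Q)\ne0$ are those with $z\le w$. The
segments of the highest weight vector are $H_i$ and $\emptyset$, and this vector
generates $L_n(\lambda)$. Now apply Lemma~\ref{lem:order}\ref{o1},\ref{o2} with
$M=\GL_n$.

\ref{in2} Let $\cQ$ consist of the products $\xi_n^rP(x)$, where $P$ is a form of degree
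$r$. Since $\xi_n=\eta_1$, its monomials correspond to arbitrary $z$ and
$w=(b,\ldots,b)$. All of them have $W(Q)=r!$.

We divide this factor out. In Definition~\ref{def:R}, replace the functional
$P\mapsto W(\xi_n^rP)$ by $P\mapsto W\bigl(\frac1{r!}\partial^rP/\partial x_n^r\bigr)$.
The new functional is defined over $\Z$ and is $\GL_{n-1}$-invariant. The resulting
operators satisfy~\eqref{eq:equiv} for $h\in\GL_{n-1}$, and they satisfy
Lemma~\ref{lem:product} with $1$ in place of $W(Q)$. So the proof of
Lemma~\ref{lem:order}\ref{o1},\ref{o2} applies to them with $M=\GL_{n-1}$ and gives the
first inequality. The second follows in the same way from the products $x_n^rP(\xi)$,
for which $z=(a,\ldots,a)$ and $w$ is arbitrary.
\end{proof}

\section{Strings}\label{strings}

In this section, a {\it module} is a finite dimensional $\Z/p\Z$-graded $\K$-space
$N=\bigoplus_cN^c$ with a nilpotent operator $t$ of degree $-1$. A string gives a module
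on which $t$ has a single Jordan block, and every module is a direct sum of such modules.
We identify a family of strings with the corresponding direct sum. The number $h(N,N')$
of the introduction is then $\dim\operatorname{Hom}(N,N')$.

Let $\rk_{a,b}N$ be the rank of $t^{b-a}:N^b\to N^a$. For $a<b$ and the string
$S=(b,\ldots,a+1)$, we have
\begin{equation}\label{eq:hom}
h(S,N)=\dim N^b-\rk_{a,b}N.
\end{equation}
The number of strings of $N$ that end with $a+1$ and have length at least $b-a$ is
\begin{equation}\label{eq:count}
n_{a,b}(N):=\rk_{a+1,b}N-\rk_{a,b}N=\dim\bigl(t^{b-a-1}N^b\cap\ker t\bigr).
\end{equation}
In particular, the ranks determine $N$ up to isomorphism.

Let $N_1,\ldots,N_{n-1}$ be segments of length less than $p$. Let $V(N_i)$ have a basis
$v_{i,c}$, $c\in N_i$, with $v_{i,c}$ of degree $c$, and put
$V(N):=\bigoplus_iV(N_i)$. Let $\cE(N)$ be the affine space of operators $t$ of degree
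$-1$ on $V(N)$ such that
$$
tv_{i,c}\in v_{i,c-1}+V(N_1)+\cdots+V(N_{i-1}),
$$
where $v_{i,c-1}:=0$ if $c-1\notin N_i$. The first assertion of the next lemma is the
known description of generic extensions; compare~\cite{DD}.

\begin{lemma}\label{lem:generic}
For $t$ in a dense open subset of $\cE(N)$, the module $(V(N),t)$ is isomorphic to the
module $N$ of Definition~\ref{def:strings}. Moreover, $\rk_{a,b}N=\rho_{a,b}(N)$.
\end{lemma}
\begin{proof}
We use induction on the total length of the segments. Let $N_k$ be the first nonempty
segment and $c$ its least element. A bar will indicate that $c$ has been deleted from
$N_k$. Consider three functions of $(a,b)$: the generic rank, $\rk_{a,b}N$ and
$\rho_{a,b}(N)$. It suffices to show that each of them satisfies
$$
r_{a,b}=\bar r_{a,b}\ \text{ if }a\not\equiv c,\qquad
r_{a,b}=\min\{\bar r_{a,b}+1,\ \bar r_{a+1,b}\}\ \text{ if }a\equiv c,
$$
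where $\bar r_{b+1,b}:=\infty$.

For $\rk_{a,b}N$, this follows from Definition~\ref{def:strings} and~\eqref{eq:count}.

An operator $t\in\cE(N)$ is given by $\bar t\in\cE(\bar N)$ and a linear form $\theta$ on
$V(\bar N)^{c+1}$, namely the coefficient of $v_{k,c}$. The only constraint is
$\theta(v_{k,c+1})=1$ if $c+1\in N_k$, and rescaling $\theta$ does not change the
isomorphism class. The rank can differ from that of $\bar t$ only if $a\equiv c$. If
moreover $a<b$, it is greater by one exactly when $\theta$ is nonzero on the space
in~\eqref{eq:count} formed for $\bar t$. This gives the recursion for the generic rank.

For $\rho_{a,b}$, we may assume $z_i=a$ for $i<k$. Suppose $a\not\equiv c$. A path with
$z_k\equiv c$ can be altered by decreasing $z_k$ by one, and $N_k(c-1)=0$. So the minimum
is unchanged. Suppose $a\equiv c$. The minimum over paths with $z_k=a$ is
$\rho_{a,b}(\bar N)+1$, because $\bar N_k(a)=0$. The minimum over the other paths is
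$\rho_{a+1,b}(N)=\rho_{a+1,b}(\bar N)$.
\end{proof}

The defect is defined whenever all $A_i$ and $B_i$ have length less than $p$. For
$s=0,1$, let $C^s$ be the space of linear maps $V(A)\to V(B)$ of degree $-s$ that take each
$V(A_j)$ into $\sum_{i<j}V(B_i)$. Then
\begin{equation}\label{eq:euler}
\dim C^0-\dim C^1=\sum\nolimits_{i<j}\langle A_j,B_i\rangle.
\end{equation}
We extend $\langle\ ,\ \rangle$ additively to families of segments or strings. Note that
\begin{equation}\label{eq:form}
\langle(a..b],N\rangle=N(b)-N(a).
\end{equation}
We put $\hat\mu:=(\lambda_1,\mu_1,\ldots,\mu_{n-1},\lambda_n)\in X^+(n+1)$. Thus
$\lambda\leftarrow\hat\mu$ and $\hat\mu^\circ=\mu$.

\begin{lemma}\label{lem:defect}
The defect is nonnegative. If $\lambda$ is restricted, then
$$
\df(\hat\mu,\lambda)=\df(\lambda,\mu)-|\{k:\mu_k-\mu_{k+1}\ge p\}|.
$$
\end{lemma}
\begin{proof}
Give $V(A)$ and $V(B)$ generic operators $t$. The map $\psi\mapsto t\psi-\psi t$ takes
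$C^0$ to $C^1$, and its kernel consists of homomorphisms. So the defect is nonnegative
by~\eqref{eq:euler}.

Now consider the same map from all linear maps $A\to B$ of degree $0$ to all those of
degree $-1$. Its kernel is $\operatorname{Hom}(A,B)$. Under the trace pairing, its cokernel
is dual to $\operatorname{Hom}(B,A-1)$, where $A-1$ is $A$ with all degrees lowered by one.
Hence
$$
h(B,A-1)=h(A,B)-\langle A,B\rangle.
$$
The segments of $(\hat\mu,\lambda)$ are $\hat A_k=B_k$ and $\hat B_{k+1}=A_k-1$, together
with $\hat A_n=\hat B_1=\emptyset$. Since
$\langle B_j,A_k-1\rangle=-\langle A_k,B_j\rangle$, we obtain
$$
\df(\hat\mu,\lambda)=\df(\lambda,\mu)-\sum\nolimits_k\langle A_k,B_k\rangle
-\sum\nolimits_k\langle A_k,B_{k+1}\rangle.
$$
By~\eqref{eq:form}, we have $\langle A_k,B_k\rangle=0$, because $|H_k|<p$. Also
$\langle A_k,B_{k+1}\rangle=B_{k+1}(m_k)$. This equals $1$ if $\mu_k-\mu_{k+1}\ge p$ and
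$0$ otherwise.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\lambda$ be restricted and $\df(\lambda,\mu)=0$.
\begin{enumerate}
\item\label{rg1} $H$ has a submodule isomorphic to $A$ with quotient isomorphic to $B$.
\item\label{rg2} Let $\nu\leftarrow\lambda$, and let $A'$, $B'$ be the modules of
$(\lambda,\nu)$. Suppose that they have the same graded dimensions as $A$, $B$, and that
$\rk_{a,b}A'\ge\rk_{a,b}A$ and $\rk_{a,b}B'\ge\rk_{a,b}B$ for all $a\le b$. Then
$\nu\ge\mu$ in the dominance order.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $V:=V(H)=V(A)\oplus V(B)$, $\cE:=\cE(H)$ and $q:=h(A,A)+h(A,B)$. Write $V_t$ for the
module $(V,t)$. The operators in $\cE$ that preserve $V(A)$ form an affine subspace of
codimension $\dim C^1$, which maps onto $\cE(A)\times\cE(B)$. By Lemma~\ref{lem:generic},
it has a dense open subset $\cE_\mu$ on which the submodule and the quotient are
isomorphic to $A$ and $B$.

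Extend each $\psi\in C^0$ by zero on $V(B)$. Conjugation by $1+\psi$ preserves $\cE$. Let
$\mathcal Z$ be the constructible set of pairs
$$
(t,\iota)=\bigl((1+\psi)t_0(1+\psi)^{-1},\ (1+\psi)\iota_0\bigr),
$$
where $\psi\in C^0$, $t_0\in\cE_\mu$, and $\iota_0:A\to(V(A),t_0)$ is an isomorphism. The
image of $\iota$ is the graph of $\psi$, so $(t,\iota)$ determines $(\psi,t_0,\iota_0)$.
By~\eqref{eq:euler} and the vanishing of the defect,
$$
\dim\mathcal Z=\dim C^0+\dim\cE-\dim C^1+h(A,A)=\dim\cE+q.
$$
For $(t,\iota)\in\mathcal Z$, the map $\iota:A\to V_t$ is an embedding with cokernel $B$.
Hence $h(A,V_t)\le q$, and the fibres of $\mathcal Z\to\cE$ have dimension at most $q$.
So this projection is dominant, which proves \ref{rg1}.

Let $\cE^\circ$ be the open set where $h(A,V_t)$ is minimal. Over $\cE^\circ$, the spaces
$\operatorname{Hom}(A,V_t)$ form a vector bundle $\mathcal V$ of rank at most $q$. The part
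of $\mathcal Z$ outside $\mathcal V$ has dimension less than $\dim\cE+q$. Therefore
$\mathcal V$ has rank $q$, and $\mathcal Z\cap\mathcal V$ is dense in $\mathcal V$. On
$\mathcal Z$, the map $A\to V/\sum_{j\le i}V(H_j)$ induced by $\iota$ has rank
$\sum_{j>i}|A_j|$. By semicontinuity,
\begin{equation}\label{eq:semi}
\text{this rank is at most }\sum\nolimits_{j>i}|A_j|\text{ on all of }\mathcal V.
\end{equation}

Now let $\nu$ be as in \ref{rg2} and take $t\in\cE_\nu$. By~\eqref{eq:hom},
$$
q\le h(A,V_t)\le h(A,A')+h(A,B')\le q.
$$
Thus $t\in\cE^\circ$, and $\rk_{a,b}A'=\rk_{a,b}A$ whenever $(b,\ldots,a+1)$ is a string of
$A$. For such $(a,b)$, formula~\eqref{eq:count} gives $n_{a,b}(A')\ge n_{a,b}(A)$. The
same inequality then holds for all $a<b$. Indeed, if $n_{a,b}(A)>0$, take the least
$b'\ge b$ such that $(b',\ldots,a+1)$ is a string of $A$; then
$$
n_{a,b}(A)=n_{a,b'}(A)\le n_{a,b'}(A')\le n_{a,b}(A').
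$$
The sum of the $n_{a,b}$ over $0\le a<p$ and $b>a$ is the dimension. So all these
inequalities are equalities, and $A'\cong A$.

Hence $\mathcal V$ contains a pair $(t,\iota)$ with $\iota(A)=V(A')$. By~\eqref{eq:semi},
we get $\sum_{j>i}|A'_j|\le\sum_{j>i}|A_j|$ for all $i$, with equality for $i=0$. This says
that $\nu\ge\mu$.
\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We assume $\lambda_n=0$ and put $b:=m_i+1$. A lower set $Y$ and an upper set $Z$ of $\Pi$
have the form
$$
Y=\{(k,g):g<y_k\},\qquad Z=\{(k,g):g\ge z_k\},
$$
where $y_i,\ldots,y_{j-1}$ and $z_i,\ldots,z_{j-1}$ are weakly decreasing sequences in
$[0..d]$. We put
$$
\sigma(Y):=|\mathfrak C\cap Y|-|\mathfrak X\cap Y|,\qquad
\tau(Z):=|\mathfrak Y\cap Z|-|\mathfrak X\cap Z|,
$$
the latter only if $j<n$. Every nonempty lower set contains $(i,0)\in\mathfrak C$, and the
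smallest nonempty upper set is $\{(j-1,d-1)\}$. So by Hall's marriage theorem,
condition~\ref{low1} means that $\sigma(Y)>0$ for all $Y\ne\emptyset$, and
condition~\ref{low2} means that $\tau(Z)>0$ for all $Z\ne\emptyset$.

For a segment $N=(a..a']$, we have
$N(c)-N(c+1)=\delta_{c\equiv a'}-\delta_{c\equiv a}$, where $\delta$ is the indicator of a
condition. Summing these differences gives
\begin{equation}\label{eq:sigma}
\begin{aligned}
\sigma(Y)&=\sum\nolimits_{k\in[i..j)}\bigl(A_k(b-y_k)-A_k(b)\bigr),\\
\tau(Z)&=\sum\nolimits_{k\in[i..j)}\bigl(B_{k+1}(b-1-z_k)-B_{k+1}(b-1-d)\bigr).
\end{aligned}
\end{equation}

Let $M$ be the group of lower unitriangular matrices supported on the indices $[i..j]$.
Let $\nu$ be obtained from $\mu$ by subtracting $d$ from $\mu_i$ and, if $j<n$, adding $d$
to $\mu_j$. If $F$ exists, then it lies in the hyperalgebra of $M$. In that case
$\nu\leftarrow\lambda$ and $f_{\nu,\lambda}\in\K Mf_{\mu,\lambda}$. Passing from $\mu$ to
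$\nu$ moves the segment $J:=[b-d..b)$ from $A_i$ to $B_i$. As $d<p$, we have
$J(b)=J(b-1-d)=0$.

\smallskip
{\it Case $j=n$, ``if part''.} Take $\eps=1$ and $r=0$. Let $\cQ$ consist of the
polynomials of degree at most $d$ in $x_i,\ldots,x_{n-1}$, and compute orders at
$u=-(b-d)$. The monomials of $\cQ$ have $W(Q)=1$, and they correspond to the lower sets by
$y_k=d-\beta_k$. By~\eqref{eq:order} and~\eqref{eq:sigma}, the order is a constant plus
$\sigma(Y)$. So the minimum is attained only at $X_i^d$. The other monomials span the
polynomials in which $x_i^d$ has coefficient zero, and this subspace is
$\Tr_{n-1}$-stable. By Lemma~\ref{lem:order}\ref{o3} and~\eqref{eq:lowering}, the space
$U^-(n)f_{\mu,\lambda}$ contains a nonzero high weight vector of weight $\nu$. Taking a
homogeneous component of the operator gives $F$.

\smallskip
{\it Case $j=n$, ``only if part''.} Take $\eps=0$ and $r=d$. Let $\cQ$ consist of the
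products of $\xi_n^d$ with the forms of degree $d$ in $x_i,\ldots,x_n$. This space is
stable under $\Tr_{n-1}$ and under $M$. Its monomials have $W(Q)=d!\ne0$, and they again
correspond to the lower sets by $y_k=d-\beta_k$. At $u=-b$, the order for $\mu$ is
$c_0+\sigma(Y)$ with a constant $c_0$. The order for $\nu$ is
$c_0+\sigma(Y)-\delta_{Y\ne\emptyset}$.

If $\sigma(Y)\le0$ for some $Y\ne\emptyset$, then the minimum for $\mu$ is attained at a
nonempty set. Hence $o(\cQ,f_{\nu,\lambda})<o(\cQ,f_{\mu,\lambda})$, contrary to
Lemma~\ref{lem:order}\ref{o2}.

\smallskip
{\it Case $j<n$.} Take $\eps=1$ and $r=d$. Let $\cQ$ be spanned by the products of
polynomials of degree at most $d$ in $x_i,\ldots,x_{n-1}$ with forms of degree $d$ in
$\xi_1,\ldots,\xi_j$. This space is stable under $\Tr_{n-1}$ and under $M$.
By~\eqref{eq:nonzero}, a monomial of $\cQ$ with $W(Q)\ne0$ has $\beta_k=\gamma_{k+1}=0$ for
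$k<i$ and $\beta_k=\gamma_{k+1}=d$ for $j\le k<n$. Such monomials correspond to the pairs of
disjoint sets $Y$, $Z$ by
$$
y_k=d-\beta_k,\qquad z_k=d-\gamma_{k+1}\qquad(i\le k<j).
$$
The order at $u=-b$ is $c_0+\sigma(Y)+\tau(Z)$ with a constant $c_0$.

If \ref{low1} and \ref{low2} hold, then the minimum is attained only at
$X_i^d\eta_{j+1}^d$. The other monomials span the $\Tr_{n-1}$-stable subspace where
$x_i^d\xi_j^d$ has coefficient zero. We obtain $F$ as before.

Conversely, let $F$ exist. Then $L_{n-1}(\nu)$ is a composition factor of the Weyl module
with highest weight $\mu$. By the linkage principle~\cite[II.6]{J}, the multisets of
residues $\{m_i-d,m_j+d\}$ and $\{m_i,m_j\}$ coincide. Hence $m_j\equiv m_i-d$. So the
segment $(m_j..m_j+d]$, which moves from $B_j$ to $A_j$, is congruent to $J$. The order for
$\nu$ is therefore
$$
c_0+\sigma(Y)+\tau(Z)-\delta_{Y\ne\emptyset}-\delta_{Z\ne\emptyset}.
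$$
By Lemma~\ref{lem:order}\ref{o2}, the minimum for $\mu$ can be attained only at
$Y=Z=\emptyset$. Taking $Z=\emptyset$ gives \ref{low1}, and taking $Y=\emptyset$ gives
\ref{low2}.
\end{proof}

We now explain the remark on $d\ge p$ made in the introduction. Let $\mu$ be normal, let
$d$ be arbitrary, and suppose that $f_{\nu,\lambda}\in\K Mf_{\mu,\lambda}$ with $M$ and
$\nu$ as above. By Proposition~\ref{prop:steinberg}, both vectors are pure tensors in
Steinberg's factorization of $L_n(\lambda)$. Hence
$f_{\nu^{(k)},\lambda^{(k)}}\in\K Mf_{\mu^{(k)},\lambda^{(k)}}$ for every $k$. The weights
$\nu^{(k)}$ and $\mu^{(k)}$ can differ only at positions $i$ and $j$, and by less than $p$.
So each digit either stays fixed or makes a step covered by Theorem~\ref{thm:lower}.

\begin{proof}[Proof of Theorem~\ref{thm:socle}]
\ref{soc1} Suppose that $\K\GL_{n-1}f_{\mu,\lambda}$ is not simple. Then it contains some
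$f_{\nu,\lambda}$ with $\nu<\mu$. We apply Proposition~\ref{prop:ineq}\ref{in2}, reading
$\rho_{a,b}$ as a rank by Lemma~\ref{lem:generic}. For large $b-a$, the ranks $\rk_{a,b}$
vanish. So the graded dimensions of $A'$ and $B'$ are at least those of $A$ and $B$. Both
pairs add up to the graded dimension of $H$, so the dimensions are equal. The two
inequalities now become the hypotheses of Lemma~\ref{lem:rigid}\ref{rg2}. Hence
$\nu\ge\mu$, a contradiction. By Lemma~\ref{lem:zigzag}, the weight $\lambda^\circ$ is
normal for $\mu$.

By Lemma~\ref{lem:defect}, the weight $\hat\mu$ is restricted and
$\df(\hat\mu,\lambda)=0$. The previous paragraph, applied to this pair and to
$\GL_{n+1}$, shows that $\hat\mu^\circ=\mu$ is normal for $\lambda$. So $\mu$ is good by
Lemma~\ref{lem:zigzag}.

\smallskip
\ref{soc2} We use induction on the number of terms of the sequence
$\lambda_1,\mu_1,\ldots,\mu_{n-1},\lambda_n$ that exceed $\lambda_n$. If there are none,
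the defect is zero.

{\it Step 1: deleting $B_1$.} We put
$$
\lambda^*:=(\mu_1,\ldots,\mu_{n-1},\lambda_n),\quad
\mu^*:=(\lambda_2,\ldots,\lambda_n),\quad
\tilde\lambda:=(\mu_1,\lambda_2,\ldots,\lambda_n).
$$
By Proposition~\ref{prop:steinberg}, the weights $\mu$ and $\lambda^*$ are restricted. By
Lemmas~\ref{lem:zigzag} and~\ref{lem:trunc}\ref{tr2}, the weight $\mu^*$ is normal for
$\lambda^*$. By Lemma~\ref{lem:trunc}\ref{tr1}, the weight $(\lambda^*)^\circ$ is normal
for $\mu^*$. So $\mu^*$ is good for $\lambda^*$.

The segments of $(\tilde\lambda,\mu)$ are those of $(\lambda,\mu)$ with $B_1$ replaced by
$\emptyset$. Denote the corresponding families by $A$, $\tilde B$, $\tilde H$. The strings
of $\tilde B$ are initial parts of strings of $B$. Up to a shift of degrees, the two
families of $(\lambda^*,\mu^*)$ are $\tilde B$ and $A$. So the inductive hypothesis applies,
and $\df(\lambda^*,\mu^*)=0$.

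Prefixing $\mu_1$ to both $\lambda^*$ and $\mu^*$ adds two empty segments and shifts all
the others by one. This does not change the defect. The resulting pair is the one that
Lemma~\ref{lem:defect} attaches to $(\tilde\lambda,\mu)$. Hence
$\df(\tilde\lambda,\mu)=0$. By Lemma~\ref{lem:rigid}\ref{rg1}, the module $A$ embeds in
$\tilde H$.

Since $\langle A_1,B_1\rangle=0$, formulas~\eqref{eq:hom} and~\eqref{eq:form} give
\begin{equation}\label{eq:sum}
\begin{aligned}
\df(\lambda,\mu)&=h(A,B)-h(A,\tilde B)-\langle A,B_1\rangle\\
&=\sum\nolimits_S\bigl(\rho_{a,b}(\tilde B)-\rho_{a,b}(B)+B_1(a)\bigr),
\end{aligned}
\end{equation}
where $S=(b,\ldots,a+1)$ runs over the strings of $A$. The defect is nonnegative, so it
suffices to show that no summand is positive. This is clear if $B_1(a)=0$. We fix $S$ with
$B_1(a)=1$ and put $c:=\min\{b,a+p-1\}$.

{\it Step 2: $\rho_{a,c}(B)>\rho_{a,c}(\tilde B)$.} Suppose that these numbers are equal.
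Let $w$ be a path in $[a..c]$ optimal for $B$. Then $B_1(w_1)=0$, and $w$ is optimal for
$\tilde B$. Let $z$ be a path in $[a..c]$ optimal for $\tilde H$. As
$\tilde H_1(a)=A_1(a)=0$, we may assume $z_1=a$. Let $z\vee w$ and $z\wedge w$ be the
componentwise maximum and minimum. The first entry of $z\vee w$ is $w_1$, so
$$
B[z\vee w]=\tilde B[z\vee w]=\tilde B[z]+\tilde B[w]-\tilde B[z\wedge w]\le\tilde B[z].
$$
Since $\mu$ is normal for $\lambda$, Proposition~\ref{prop:ineq}\ref{in1} yields
$$
\rho_{a,c}(H)\le A[z]+B[z\vee w]\le\tilde H[z]=\rho_{a,c}(\tilde H).
$$
Consequently, a path $s$ optimal for $H$ is optimal for $\tilde H$ and has $B_1(s_1)=0$.
In particular, $s_1>a$. Thus $\rho_{a+1,c}(\tilde H)\le\rho_{a,c}(\tilde H)$, that is,
$n_{a,c}(\tilde H)=0$. But $S$ embeds in $\tilde H$ and $a<c\le b$, so
$n_{a,c}(\tilde H)>0$ by~\eqref{eq:count}. This contradiction proves the inequality.

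{\it Step 3.} Suppose $c<b$. Then $S$ has length at least $p$. Moreover,
$\rk_{a,a+p-1}B>0$ by Step~2, so $B$ also has a string of length at least $p$. This is
excluded by hypothesis. Hence $c=b$, and Step~2 shows that the summand of $S$
in~\eqref{eq:sum} is not positive.

Finally, the level of $\mu$ equals $\dim B$. This gives the last assertion of the theorem.
\end{proof}

\begin{proposition}\label{prop:sharp}
For every $p$, there exist a restricted $\lambda$ and a weight $\mu$ of level $p$ such that
$\mu$ is good for $\lambda$ and $\df(\lambda,\mu)>0$.
\end{proposition}
\begin{proof}
Let $n=2p(2p-2)+1$ and $\lambda_n=0$. Let $\lambda_i-\lambda_{i+1}$ equal $1$ for
$i=k(2p-2)$, $k=1,\ldots,2p$, and $0$ otherwise. The $k$th nonempty segment $H_i$ consists
of one number, congruent to $k+1$. So $H$ is a single string of length $2p$.

Suppose that $\mu$ has level $p$ and defect zero. By Lemma~\ref{lem:rigid}\ref{rg1}, both
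$A$ and $B$ are the string of length $p$ ending with $2$. So $h(A,B)=1$. By
Definition~\ref{def:strings}, each of $A$, $B$ is formed from segments with numbers
$k_1<\cdots<k_p$, where $k_s\equiv s$. The family that does not use $k=1$ must then use
$k=p+1,\ldots,2p$. Hence $\sum_{i<j}\langle A_j,B_i\rangle$ is either $0$ or
$\langle A,B\rangle$, which is also $0$. The defect is thus $1$, a contradiction.

On the other hand, $L_n(\lambda)$ is simple over the Lie algebra, whose root vectors change
the last entry of a weight by at most one. This entry takes the values $0$ and $2p$, so it
takes the value $p$. The corresponding $\GL_{n-1}$-summand of $L_n(\lambda)$ has a simple
submodule. This gives a good weight of level $p$.
\end{proof}

For a $p$-restricted partition $\lambda$ of $r$ and $n>r$, let $D_\lambda$ be the
$(1^r,0^{n-r})$-weight space of $L_n(\lambda)$. These are the simple modules of the
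symmetric group $\Sigma_r$. The same weight space is zero if $\lambda$ is not
$p$-restricted~\cite[Chapter~6]{G}.

\begin{corollary}\label{cor:sym}
Let $1\le k<p$ and $k\le r$. The socle of the $\Sigma_{r-k}$-module
$(D_\lambda)^{\Sigma_k}$ is the direct sum of the modules $D_\mu$, where
$\mu\leftarrow\lambda$ has level $k$ and $\df(\lambda,\mu)=0$.
\end{corollary}
\begin{proof}
Let $L$ be the sum of the weight spaces of $L_n(\lambda)$ with last entry $k$. It is a
polynomial $\GL_{n-1}$-module of degree $r-k$. Let $e$ be the idempotent of the Schur
algebra that projects to the weight $(1^{r-k},0,\ldots,0)$. For $k<p$, the $k$th divided
power of the natural module is the summand of the $k$th tensor power cut out by the
symmetrizer. Hence $eL\cong(D_\lambda)^{\Sigma_k}$.

By Proposition~\ref{prop:steinberg}, $e$ kills no simple submodule of $L$. A simple
submodule $D$ of $eL$ generates a submodule $L'$ of $L$ with $eL'=D$. Any simple submodule
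of $L'$ then contains $D$, so $L'$ is simple. Thus $e$ takes the socle of $L$ onto the
socle of $eL$, and Theorem~\ref{thm:socle} applies.
\end{proof}

\section{Appendix: Notation}

\noindent
\begin{tabular}{p{3.6cm}p{8.2cm}}
$\ell_i$, $m_i$ & $\lambda_i-i$, $\mu_i-i$;\\
$\mathfrak C$, $\mathfrak X$, $\mathfrak Y$ & subsets of $[i..j)\times[0..d)$,
  Section~\ref{intro};\\
$A_i$, $B_i$, $H_i$ & $(\ell_{i+1}+1..m_i]$, $(m_i..\ell_i]$ and their union;\\
$A$, $B$, $H$ & their families of strings, Definition~\ref{def:strings};\\
$N(c)$ & number of elements of $N$ congruent to $c$;\\
$h$, $\langle\ ,\ \rangle$, $\df$ & Section~\ref{intro};\\
$\lambda^\circ$, $\hat\mu$ & $(\lambda_2,\ldots,\lambda_{n-1})$,
  $(\lambda_1,\mu_1,\ldots,\mu_{n-1},\lambda_n)$;\\
$\Delta_i$, $\Delta'_i$, $g_0$ & Section~\ref{vectors};\\
$W$, $R_Q$, $\beta_i$, $\gamma_i$ & Section~\ref{coeff};\\
$N[z]$, $\rho_{a,b}(N)$ & $\sum_iN_i(z_i)$ and its minimum over paths in $[a..b]$;\\
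$\rk_{a,b}$, $n_{a,b}$, $\cE(N)$ & Section~\ref{strings}.
\end{tabular}

\end{document}
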